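\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}\newcommand{\p}{\mathbf P}\newcommand{\one}{\mathbf 1}
\newcommand{\sL}{\mathsf L}\newcommand{\sR}{\mathsf R}\newcommand{\sD}{\mathsf D}
\newcommand{\CC}{\mathcal C}\newcommand{\CB}{\mathcal B}\newcommand{\CG}{\mathcal G}
\newcommand{\SLE}{{\rm SLE}}\newcommand{\wt}{\widetilde}\newcommand{\ol}{\overline}
\newcommand{\eps}{\epsilon}

\title{Shortest paths in Gaussian free field light cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

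\begin{abstract}
The light cones of the Gaussian free field give the plane a random causal structure. For $\kappa\in(0,2)$ they first become space-filling at the critical opening angle $\theta_c=\pi\kappa/(4-\kappa)$, which is where the $\SLE_\kappa(\rho)$ processes that trace them cease to exist. We construct the shortest-path distance associated with the critical light cones on an independent $\sqrt\kappa$-Liouville quantum gravity surface. This directed metric is determined by the surface and the field, it is characterized by four axioms, and it scales as quantum area to the power $2/(4+\kappa)$.

We show that it is the scaling limit of shortest directed path lengths in infinite bipolar-oriented planar maps, for all non-degenerate critical face weights with exponential tails. The case of uniform triangulations ($\kappa=4/3$) proves the shortest-path scaling limit conjectured by Borga and Gwynne.
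\end{abstract}

\tableofcontents

\section{Introduction}

Fix $\kappa\in(0,4)$, let $\chi=2/\sqrt\kappa-\sqrt\kappa/2$, and let $h$ be a Gaussian free field (GFF). The \textbf{light cone} from $z$ with opening angle $\theta\in[0,\pi]$ is the closure of the set of points reachable from $z$ along flow lines of $e^{ih/\chi}$ whose angles vary in a fixed interval of length $\theta$ \cite{IG1,IG4}. Miller and Sheffield \cite{MS} identified the light cones whose opening angle is less than
\[\theta_c=\frac{\pi\kappa}{4-\kappa}\]
with the ranges of $\SLE_\kappa(\rho)$ processes with $\rho<-2$. For $\kappa<2$ this regime ends at $\theta=\theta_c$, or equivalently at $\rho=-2-\frac\kappa2$. There the light cone fills the region between its two boundaries \cite{MS,Mil}.

A light cone records which points can be reached. One also wants to know how long it takes to reach them. Borga and Gwynne \cite{BG} proposed that the answer on a Liouville quantum gravity (LQG) surface is given by a \emph{directed LQG metric}, and that this metric is the scaling limit of directed distances in bipolar-oriented planar maps. It would be a directed counterpart of the Brownian map \cite{LG,Mie} and the LQG metric \cite{DDDF,GM}, and an LQG counterpart of the directed landscape \cite{DOV}. For uniform triangulations they found the shortest-path exponent $3/8$ and proved that the Busemann function along one line converges to a stable process. Borga, Gwynne, and Wang \cite{BGW} obtained analogous results, with exponent $1/3$, for spanning-tree-decorated maps. In both works the metric itself is conjectural. Here we construct it at the critical angle for every $\kappa\in(0,2)$, compute its exponent, and prove convergence.

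Throughout, $\kappa\in(0,2)$ and
\begin{equation}\label{eq:const}
\omega=\frac{\pi\kappa}4,\qquad \nu=1+\frac\kappa4,\qquad \beta=\frac1{2\nu}=\frac2{4+\kappa},\qquad \zeta=\frac{\pi-\omega}2 .
\end{equation}
Let $Z=(L,R)$ be a pair of two-sided standard Brownian motions with correlation $-\cos\omega$. This process encodes a $\sqrt\kappa$-quantum cone together with the space-filling $\SLE_{16/\kappa}$ curve $\eta'$ of an independent GFF, parameterized by quantum area \cite{DMS,GHMS}. We identify the boundary of $\eta'((-\infty,s])$ with $\R$ by means of quantum length, with $\eta'(s)$ at $0$.

A boundary point $x$ at time $s$ has position $x+R_t-R_s$ at time $t$ if $x>0$, and position $x-(L_t-L_s)$ if $x<0$, up to the time $\tau$ at which it reaches $0$. For $t\le\tau$ we let $\phi_{s,t}(x)=\psi_{s,t}(x)$ be this position. For $t\geq\tau$ we let $\psi_{s,t}(x)=R_t-\min_{[\tau,t]}R$ and $\phi_{s,t}(x)=U_t^+-U_t^-/(2\cos\omega)$, where $U_\tau=0$ and
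\begin{equation}\label{eq:sde}
dU=\one_{\{U>0\}}\,dR-2\cos\omega\,\one_{\{U\le0\}}\,dL .
\end{equation}
This is the skew perturbed Tanaka equation in natural scale. It has a pathwise unique strong solution \cite[Section~2]{Bor}. Let
\[\CC_{s,t}=\{(x,y):\phi_{s,t}(x')\le y\le\psi_{s,t}(x'')\text{ for all rational }x'<x<x''\}.\]

These objects describe the critical light cones. Indeed, $\psi$ follows the flow lines which form the $R$-side of the boundary. A flow line at angle $\theta$ from that side is encoded by a skew Brownian motion \cite{GHS,Bor}, whose excursions are positive with odds $\sin((\pi-\theta)(1-\frac\kappa4)):\sin(\theta(1-\frac\kappa4))$ \cite{ASY}. The odds for $\phi$ are $2\cos\omega:1$, which is the case $\theta=\theta_c$. So, for fixed $s<t$, the point $\eta'(t)$ lies in the critical light cone from $\eta'(s)$ exactly when $\phi_{s,t}(0)\le0$. This dictionary serves only to interpret the results. The proofs use $Z$ alone.

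We next describe the discrete models. Let $(\sL_t,\sR_t)_{t\in\Z}$ be a random walk with step $(1,-1)$ with probability $p$ and step $(-i,j)$, $i,j\ge0$, with probability $p_{ij}$. We assume that the steps are centered, that they have an exponential moment, and that $p_{ij}>0$ for some $i\ne j$. The variances and the correlation $-\cos\omega$ are then given by
\begin{equation}\label{eq:cov}
\sigma_L^2=\sum i(i+1)p_{ij},\quad \sigma_R^2=\sum j(j+1)p_{ij},\quad \sigma_L\sigma_R\cos\omega=\sum i(j+1)p_{ij}.
\end{equation}
The walk encodes an infinite bipolar-oriented map with edges $(e_t)_{t\in\Z}$ \cite{KMSW}; see Section~\ref{ss:maps}. Uniform triangulations correspond to $p=p_{10}=p_{01}=\frac13$, and uniform bipolar-oriented maps to $p_{ij}=2^{-i-j-3}$. Both have $\kappa=4/3$. Every $\kappa\in(0,2)$ can be obtained from weights $p_{11}$ and $p_{m0}=p_{0m}$.

Let $d(s,t)\le\infty$ be the least number of edges in a directed path whose first edge is $e_s$ and whose last edge is $e_t$. Let $Z^n_t=n^{-1/2}(\sL_{\lfloor nt\rfloor}/\sigma_L,\sR_{\lfloor nt\rfloor}/\sigma_R)$.

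\begin{theorem}\label{thm:main}
For each $\kappa\in(0,2)$ there are random variables $D(s,t)\in(0,\infty]$, $s<t$, such that $D(s,t)$ is determined by the increments of $Z$ on $[s,t]$ and the following hold almost surely for any fixed times.
\begin{enumerate}[(i)]
\item $D(s,u)\le D(s,t)+D(t,u)$.
\item $D(s,t)<\infty$ if and only if $\phi_{s,t}(0)\le0$.
\item Replacing $Z$ by $r^{-1/2}(Z_{u+r\,\cdot}-Z_u)$ replaces $D(s,t)$ by $r^{-\beta}D(u+rs,u+rt)$.
\end{enumerate}
Moreover, for every step distribution as above with parameter $\kappa$ there is a constant $c_*>0$ such that
\[\big(Z^n,\ (c_*n^{-\beta}d(\lfloor ns\rfloor,\lfloor nt\rfloor))_{s<t}\big)\longrightarrow\big(Z,(D(s,t))_{s<t}\big)\]
in law, locally uniformly in the first coordinate and in the sense of finite-dimensional distributions in the second.
\end{theorem}

To characterize $D$, we record the distance $K_{s,t}(x,y)$ from each boundary point $x$ at time $s$ to each boundary point $y$ at time $t$. We write $*$ for the min-plus product, so that for example $(K*f)(x)=\inf_y[K(x,y)+f(y)]$.

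A \textbf{profile} is a random lower semicontinuous function $f$ on $\R$ such that $f(x)-f(0)$ and $f(-x)-f(0)$, $x\ge0$, are independent strictly $\nu$-stable processes with
\begin{equation}\label{eq:profile}
\E e^{i\lambda(f(x)-f(0))}=\exp(-x\lambda^\nu e^{i\zeta}),\qquad \E e^{i\lambda(f(-x)-f(0))}=\exp(-x\lambda^\nu e^{i(\omega-\zeta)})
\end{equation}
for $\lambda>0$. We call $g$ a \textbf{dual profile} if $g(-\,\cdot)$ is a profile. The interval of boundary points visited during $[s,t]$ is
\[S_{s,t}=[\min_{[s,t]}L-L_s,\ R_s-\min_{[s,t]}R].\]

Fix a countable subfield $\T$ of $\R$. A family of lower semicontinuous functions $K_{s,t}\colon\R^2\to[0,\infty]$, indexed by $s<t$ in $\T$ and coupled with $Z$, is \textbf{admissible} if the following hold.
\begin{enumerate}[({A}1)]
\item The data in an interval (the increments of $Z$ and the kernels with both times in the interval) have a shift-invariant law. The data in intervals with disjoint interiors are independent.
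\item $K_{s,u}=K_{s,t}*K_{t,u}$ for $s<t<u$.
\item $K_{s,t}$ is finite exactly on $\CC_{s,t}$, and it vanishes there when $x\notin S_{s,t}$. Its supremum $\Delta_{s,t}$ over $\CC_{s,t}$ satisfies $\E\Delta_{s,t}^q\le C_q(t-s)^{q\beta}$ for every $q\ge1$.
\item If a profile $f$ and a dual profile $g$ are independent of $K_{s,t}$, then $K_{s,t}*f$ is a profile and $g*K_{s,t}$ is a dual profile.
\end{enumerate}

\begin{theorem}\label{thm:unique}
There is exactly one admissible family, and it is determined by $Z$. It is the scaling limit of the boundary-to-boundary distances in each of the above maps with parameter $\kappa$, and $D(s,t)=K_{s,t}(0,0)$.
\end{theorem}

The topology is specified in Section~\ref{ss:limit}. By uniqueness, enlarging $\T$ does not change $K_{s,t}$, so it is defined for all real $s<t$.

Our last result identifies $\beta$ in terms of the light cones alone. A \textbf{causal path} is a family $(x_t)$, indexed by the dyadic rationals in $[0,1]$, with $(x_s,x_t)\in\CC_{s,t}$ for all $s<t$. It is a \textbf{geodesic} if $K_{s,t}(x_s,x_t)$ is additive. Call a dyadic interval $[s,t]$ active if $x_s\in S_{s,t}$. The \textbf{quantum dimension} of the path is the Hausdorff dimension of the set of times which lie in an active interval of every generation. For a flow line it is $1/2$.

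\begin{theorem}\label{thm:dim}
Almost surely, for every $(x,y)$ with $0<K_{0,1}(x,y)<\infty$, each causal path from $x$ to $y$ has quantum dimension at least $2/(4+\kappa)$. Moreover, there are geodesics of exactly this dimension with endpoints arbitrarily close to $(x,y)$.
\end{theorem}

The proof of uniqueness goes as follows. The probability that a geodesic between two profiles is active in an interval of length $r$ is a persistence probability for a stable process, and it has order exactly $r^{1-\beta}$. Hence the length of the geodesic in a second admissible metric stays bounded under refinement. Each scale at which the two metrics disagree adds a fixed amount to a similar bounded quantity, so they agree asymptotically at small scales. We then exchange one metric for the other, one interval at a time.

Several ideas come from earlier work. The use of a one-step recursion for Busemann increments is from \cite{BG}, where \eqref{eq:profile} appears for triangulations. It resembles the Burke property of last passage percolation \cite{BCS}. Showing that geodesics meet regions where one metric beats the other is the strategy of \cite{GM}. An exchange argument was used to characterize the directed landscape in \cite{DZ}. The discrete flow $\ol\phi$ below is a coalescent-walk process in the sense of \cite{BM}.

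\subsection*{Outline}
Section~\ref{s:prelim} collects facts about bipolar-oriented maps and stable processes. In Section~\ref{s:exist} we find the stationary distance profiles, bound the diameter, and show that subsequential limits are admissible. Theorems~\ref{thm:main} and~\ref{thm:unique} are proved in Section~\ref{s:unique}, and Theorem~\ref{thm:dim} in Section~\ref{s:dim}.

\section{Preliminaries}\label{s:prelim}

We write $O_\p(a_n)$ for a sequence of random variables which is tight after division by $a_n$. The oscillation of a planar process is the larger of the oscillations of its coordinates.

\subsection{Bipolar-oriented maps}\label{ss:maps}

At time $t$, the part of the map built so far lies to the left of a bi-infinite directed path $(v^t_k)_{k\in\Z}$. We call $k$ the \emph{position} of $v^t_k$, and $e_t$ is the edge from $v^t_0$ to $v^t_1$.

An \emph{edge step} $(1,-1)$ lowers every position by one. A \emph{face step} $(-i,j)$ attaches a face whose left side is $v^t_{-i},\dots,v^t_1$ and whose right side is a new path of $j+1$ edges. The vertices at positions $-i<k\le0$ are removed from the boundary. Positions $k\ge1$ become $k+j$, and positions $k\le-i$ become $k+i$.

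By recurrence of $\sL$ and $\sR$, the resulting map is locally finite and each edge equals $e_t$ for exactly one $t$, its \emph{index}. Indices increase along directed paths. The outgoing edges of a vertex are indexed from left to right. The map rooted at $e_0$ determines the indices: if $e_t$ is the top edge on the left side of the face to its right, then $e_{t+1}$ is the bottom edge on the right side of that face, and otherwise $e_{t+1}$ is the leftmost edge leaving the head of $e_t$.

Let $G_{s,t}(x,y)$ be the length of the shortest directed path from $v^s_x$ to $v^t_y$ which uses only $e_s,\dots,e_t$. Such a path can be viewed as a marker which stays on its vertex, may move from position $0$ to position $1$ at unit cost, and dies if its vertex is removed. Hence
\[G_{s,u}=G_{s,t}*G_{t,u}\qquad\text{and}\qquad d(s,t)=2+G_{s,t}(1,0)\quad(s<t).\]

Let $\ol\phi_{s,t}(x)$ be the position of a marker which moves only when its vertex is removed, and then goes to the top of the new face. This marker follows rightmost outgoing edges. Define $\ol\psi_{s,t}(x)$ in the same way, except that the marker also moves to $1$ whenever it is at $0$. Both maps are non-decreasing in $x$. We say that $x$ is \emph{live} if $G_{s,t}(x,\cdot)\not\equiv\infty$. A run of positions which are not live lies on the side of a single face.

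\begin{lemma}\label{lem:planar}
\begin{enumerate}[(i)]
\item If $x$ is live, then $\ol\phi_{s,t}(x)$ and $\ol\psi_{s,t}(x)$ are the smallest and largest $y$ with $G_{s,t}(x,y)<\infty$. If $y$ lies between them and $G_{s,t}(\cdot,y)\not\equiv\infty$, then $G_{s,t}(x,y)<\infty$.
\item If $y<0$, then $G_{s,t}(x',y+1)\le G_{s,t}(x,y)+1$ for some $x'\in\{x,x+1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Once a marker has visited $0$, the boundary edges between it and position $1$ have index at least $s$. So for live $x$ the two extreme markers follow allowed paths, and by monotonicity every other path stays between them. Two markers cannot change order without meeting. This gives (i).

For (ii), suppose that $G_{s,t}(x,y)<\infty$. If the boundary edge from $y$ to $y+1$ has index at least $s$, we append it to the path. Otherwise it was already on the boundary at time $s$, the path is trivial, and $G_{s,t}(x+1,y+1)=0$.
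\end{proof}

We will use two symmetries. \emph{Reversal} rotates the map by $\pi$ and reverses all edges. Directly from the rules above, it replaces $t$ by $-t$, $k$ by $1-k$, and $p_{ij}$ by $p_{ji}$, and it transposes $G$. \emph{Reflection} exchanges left and right. It preserves directed distances but reorders the edges.

\begin{lemma}\label{lem:reflect}
The reflected map, rooted at $e_0$, has the law of the map with weights $(p_{ji})$.
\end{lemma}
\begin{proof}
By \cite{KMSW}, the construction above is a bijection between finite bipolar-oriented maps with $N$ edges and walks of $N-1$ steps in the quadrant from $\{\sL=0\}$ to $\{\sR=0\}$. Weight a map by the probability of its step sequence. On these weights, reflection has the effect of replacing $p_{ij}$ by $p_{ji}$.

Any walk with $n$ steps and oscillation at most $\sqrt n$ can be completed to such a quadrant walk by adding $O(\sqrt n)$ edge steps at each end. So the maps with $n\le N\le2n$ have total weight at least $e^{-O(\sqrt n)}$. For i.i.d.\ steps, deviations in the frequency of any finite pattern have exponentially small probability. Hence a weighted random map with $n\le N\le 2n$, rooted at a uniform edge, converges locally to the infinite map. The lemma follows.
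\end{proof}

We divide the motion of the $\ol\phi$ marker into \emph{cycles} at its arrivals at $0$ from $1$. In a cycle the marker follows $-\sL$ until its vertex is removed, and then follows $\sR$ until it returns to $0$. The cycles are i.i.d. Since $\sL$ is skip-free upwards, duality shows that it visits each level $k\ge0$ on average $1/p$ times before becoming negative. Therefore
\begin{equation}\label{eq:cycle}
\p[\text{the removal is from position $-k$, by the step }(-i,j)]=p_{ij}/p,\qquad 0\le k<i .
\end{equation}
In particular $j$ has finite mean, so a cycle lasts longer than $m$ with probability $O(m^{-1/2})$. Thus $\ell$ cycles take time $O_\p(\ell^2)$. The marker advances by at least one edge in each cycle.

\begin{lemma}\label{lem:merge}
\begin{enumerate}[(i)]
\item The largest absolute value of the indices of $e_0,\dots,e_n$ in the reflected map is $O_\p(n)$.
\item The first time $t$ at which $\ol\phi_{0,t}$ and $\ol\psi_{0,t}$ are both constant on $[-\ell,\ell]$ is $O_\p(\ell^2)$.
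\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $m$ exceeds the oscillation of the walk on $[0,n]$ by at least $2$. Then each of $e_0,\dots,e_n$ lies on a directed path from the edge $(v^0_{-m},v^0_{-m+1})$ to the edge $(v^0_m,v^0_{m+1})$. In the reflected map, $(v^0_k)_{k\geq1}$ is the path of the $\ol\phi$ marker from the root. So the second of these edges has reflected index $O_\p(m^2)$, and by reversal so does the first. Taking $m$ to be a large multiple of $\sqrt n$ gives (i).

The markers from $\pm\ell$ have both visited position $1$ by time $O_\p(\ell^2)$. The two $\ol\psi$ markers then merge once $\sR$ has dropped by $O_\p(\ell)$. The two $\ol\phi$ markers follow rightmost paths from the heads of two edges, whose reflected indices are $O_\p(\ell^2)$ by (i). In the reflected map these paths are the positive halves of the boundary at those two times, so they merge within $O_\p(\ell)$ edges. Both markers pass the merging vertex by time $O_\p(\ell^2)$. They then coincide, since each is at the first vertex of its path that has not been removed.
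\end{proof}

\subsection{Stable processes}

We recall that a strictly stable process of index in $(1,2)$ has mean zero, and that its supremum on $[0,1]$ has moments of every order below the index. On any compact interval it is, with positive probability, uniformly close to any given continuous function starting from $0$. We refer to the last fact as \emph{full support}.

\begin{lemma}\label{lem:stable}
Let $H$ be the sum of an independent profile and dual profile, with $H(0)=0$. Its two sides are i.i.d.\ stable processes, and
\begin{equation}\label{eq:persist}
\p\big[\inf_{[0,T]}H\ge-y\big]\asymp\min\{1,(y^\nu/T)^{1-\beta}\}.
\end{equation}
If $m=\min_{[-1,1]}H$, then $[(H(1)-m)(H(-1)-m)]^{\nu(1-\beta)}$ is in $L^q$ for some $q>1$.
\end{lemma}
\begin{proof}
The exponent of each side is $\lambda^\nu(e^{i\zeta}+e^{i(\omega-\zeta)})=2\sin\omega\,\lambda^\nu e^{i\omega/2}$. Zolotarev's formula gives
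\[\p[H(1)>0]=\frac12-\frac{\omega}{2\pi\nu}=\beta .\]
Now \eqref{eq:persist} is \cite[Proposition~VIII.2]{Ber}.

For the second claim, suppose that the minimum is attained in $[0,1]$, and let $I=\inf_{[0,1]}H$. The product in brackets is at most $(H(1)-I)(|I|+|H(-1)|)$. At an independent exponential time, the process minus its infimum is independent of the infimum \cite[Theorem~VI.5]{Ber}. By scaling, $(H(1)-I)|I|$ therefore has all moments of order less than $\nu$. The same is true of $(H(1)-I)|H(-1)|$ by independence.
\end{proof}

\section{Subsequential limits}\label{s:exist}

\subsection{Stationary profiles}\label{ss:burke}

Suppose that $X,\wt X$ take values in $\{-1,0,1,\dots\}$. For $|u|=1$ we let
\[a=\E u^{-X},\qquad b=\E u^{\wt X},\qquad \Phi=\sum p_{ij}b^ia^j .\]
We write $[F]_{\le0}$ for the part of a Laurent series in $u$ with powers at most $0$, and similarly for other ranges.

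\begin{lemma}\label{lem:wh}
The laws of $X$ and $\wt X$ can be chosen so that
\begin{equation}\label{eq:fixed}
[a]_{\le0}=[a\Phi]_{\le0},\qquad[b]_{\ge0}=[b\Phi]_{\ge0},\qquad ab(1-\Phi)=p,
\end{equation}
and so that for some $c_0>0$, with $u=e^{i\lambda}$ and $\lambda\downarrow0$,
\begin{equation}\label{eq:asym}
\sigma_R(1-a)\sim c_0\lambda^\nu e^{-i\zeta},\qquad\sigma_L(1-b)\sim c_0\lambda^\nu e^{i\zeta}.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: a regularized equation.} Let $q_{ij}=(1-\eps)p_{ij}$, $q=1-\sum q_{ij}$, and $\Phi_\eps=(1-\eps)\Phi$. Given laws for $X$ and $\wt X$, we define new laws as follows. With probability $q$ the new variables equal $-1$. With probability $q_{ij}$ they equal
\[\max\Big(-1,\sum_1^{j+1}X_k-\sum_1^i\wt X_k\Big)\quad\text{and}\quad\max\Big(-1,\sum_1^{i+1}\wt X_k-\sum_1^jX_k\Big),\]
where the summands are independent copies. Centering gives $\sum ip_{ij}=\sum jp_{ij}=p$, and hence $\sum(i+1)p_{ij}=\sum(j+1)p_{ij}=1$. So this continuous map preserves the compact convex set of pairs of laws with $\E[X+1],\E[\wt X+1]\le p/\eps$. By Schauder's theorem it has a fixed point.

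At a fixed point, $a(1-\Phi_\eps)$ has only powers $\ge1$ and $b(1-\Phi_\eps)$ has only powers $\le-1$. Since $b$ has only powers $\ge-1$ and $a$ has only powers $\le1$, the product $ab(1-\Phi_\eps)$ is constant. Setting $u=1$ shows that it equals $q$.

\emph{Step 2: the means are non-positive.} Since $b$ has only powers $\ge-1$ and $q/b=a(1-\Phi_\eps)$ has only powers $\geq1$, the winding number of $b$ about $0$ is $-1$. Since $|\Phi_\eps|<1$, that of $a$ is $1$.

We claim that $a(u)\notin(0,1)$. For a number $a\in(0,1)$, the function
\[J(z)=q+\sum q_{ij}z^{i+1}a^{j+1}-za\]
has $\operatorname{Re}J'<0$ on the closed unit disk. So it is injective there, and any zero is real. It decreases on $[-1,1]$, and $J(1)>0$ because $J(1)$ is strictly decreasing in $a$ and vanishes at $a=1$. Thus $J$ has no zero in the disk. As $ab(1-\Phi_\eps)=q$ says that $J(b)=0$, the claim follows.

Also $a(u)=1$ only for $u=1$, because $\p[X=-1]\geq p$. Therefore the continuous argument of $a(e^{i\lambda})$ runs from $0$ to $2\pi$ without meeting $2\pi\Z$ in between. Its derivative at $\lambda=0$ is $-\E X$, so $\E X\le0$. By symmetry $\E\wt X\le0$. The fixed points are therefore tight as $\eps\to0$. Any limit satisfies \eqref{eq:fixed} and has non-positive means.

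\emph{Step 3: the singularity.} Let $A=1-a$ and $B=1-b$. They are $O(|\lambda|)$, and they have positive real part for $u\neq1$. The last equation in \eqref{eq:fixed} says that $\E[b^{-\sL_1}a^{\sR_1}]=1$ for the walk started from the origin. Expanding this gives
\[\sigma_L^2B^2+2\sigma_L\sigma_R\cos\omega\,AB+\sigma_R^2A^2=O(|A|^3+|B|^3).\]
Hence, for one choice of sign,
\begin{equation}\label{eq:ratio}
\sigma_LB/(\sigma_RA)=e^{\pm i(\pi-\omega)}+O(\lambda)\qquad\text{as }\lambda\downarrow0 .
\end{equation}

Let $T(u)=\sum_{k\ge0}\p[X\ge k]u^k$ and define $\wt T$ likewise. Then
\[A=(1-u)(1-T(1/u)),\qquad B=(1-1/u)(1-\wt T(u)).\]
By Step 2 we have $|T|,|\wt T|\le1$ in the disk. So $\log(1-T)$ and $\log(1-\wt T)$ have imaginary parts bounded by $\pi/2$, and they belong to the Hardy space $H^2$. For $\lambda\in(0,2\pi)$,
\[F(\lambda):=\log(1-\wt T(e^{i\lambda}))-\log(1-T(e^{-i\lambda}))=\log(B/A)+i(\lambda-\pi),\]
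with principal branches, as one checks at $\lambda=\pi$. Since $|\operatorname{Im}F|\le\pi$, the sign in \eqref{eq:ratio} must be $+$. Thus $\operatorname{Im}F(0^+)=-\omega$.

Let $\delta=\omega/\pi=\nu-1$. The function
\[F_0(\lambda)=F(\lambda)-i\delta(\lambda-\pi)=F(\lambda)-\delta\log(1-e^{i\lambda})+\delta\log(1-e^{-i\lambda})\]
is continuous on the circle, and $F_0(\lambda)-F_0(0)=O(|\lambda|)$. Its Cauchy integral therefore converges as $u\uparrow1$. Up to a constant, that integral is $\log(1-\wt T(u))-\delta\log(1-u)$. So $1-\wt T(u)\sim c(1-u)^\delta$ with $c>0$.

It follows that $\E\wt X=0$. By Karamata's theorem and the monotone density theorem, $\p[\wt X\ge k]\sim c'k^{-\nu}$. This gives the second half of \eqref{eq:asym}, since $\zeta=\pi-\pi\nu/2$. The first half follows from \eqref{eq:ratio}.
\end{proof}

We now define laws on functions $f\colon\Z\to\Z\cup\{\infty\}$ modulo additive constants. A \emph{block} is a random pair $(\ell,Y)$ with
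\[M_k:=\E[u^Y;\ell=k]=\frac1p\sum_{i\ge k,\,j\geq 0}p_{ij}b^{i-k+1}a^{j+1},\qquad k\ge1 .\]
For $0\le m\le\infty$, the law $\pi_m$ is as follows. The increments $X_k=f(k)-f(k-1)$, $k\ge1$, are independent copies of $X$. Independently we take $m$ i.i.d.\ blocks and set
\[f(-\ell_1-\dots-\ell_k)=f(0)+Y_1+\dots+Y_k\qquad(k\leq m).\]
At all other negative positions, $f=\infty$.

\begin{proposition}\label{prop:burke}
Both $\pi_\infty$ and $\sum_{m<\infty}\pi_m$ are invariant for the Markov chain $f'\mapsto f=G_{0,1}*f'$.
\end{proposition}
\begin{proof}
Let $f^\circ$ be the pull-back of $f'$ through the step, with value $\infty$ at removed vertices. Then $f(0)=\min(f^\circ(0),1+f^\circ(1))$, and $f=f^\circ$ elsewhere. Suppose that $f'\sim\pi_\infty$. In both cases below, the increments and blocks of $f'$ which are not used remain i.i.d.

First suppose that $f^\circ(0)<\infty$. This happens for an edge step with $\ell_1'=1$ and for a face step with $i=0$. On this event $V=f^\circ(0)-f^\circ(1)$ has generating function $pM_1+\sum_jp_{0j}a^{j+1}=a\Phi$. If $V\le0$, then $X_1=-V$ and the next block is unchanged. If $V\ge1$, then $X_1=-1$ and $V-1$ is added to the $Y$ of the next block.

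Next suppose that $f^\circ(0)=\infty$. Then $X_1=-1$. The first block of $f$ is $(\ell'_1-1,Y'_1-1)$ for an edge step and $(i,-1-X'_1-\dots-X'_{j+1})$ for a face step. Its generating function at length $k$ is
\[u^{-1}\Big(pM_{k+1}+\sum_jp_{kj}a^{j+1}\Big)=u^{-1}M_k\,p/b .\]

Thus on $\{X_1\ge0\}$ the law of $X_1$ is given by $[a\Phi]_{\le0}=[a]_{\le0}$, and the first block is an independent block. On $\{X_1=-1\}$ the first block has generating function $u^{-1}M_k([a\Phi]_{\ge1}+p/b)$. This equals $\p[X=-1]M_k$, since $p/b=a-a\Phi$. So $f\sim\pi_\infty$.

For $\sum_m\pi_m$, the same computation applies to outputs with $m\ge1$ blocks. The four kinds of step above then come from $\pi_{m+1},\pi_m,\pi_m,\pi_{m-1}$ respectively. An output with no block arises either from the first case, with $X_1=\max(-1,-V)$, or from an edge step applied to $\pi_0$, with $X_1=-1$. By \eqref{eq:fixed} these add up to $\pi_0$.
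\end{proof}

From now on, \emph{rescaling} means dividing time by $n$, positive positions by $\sigma_R\sqrt n$, and negative positions by $\sigma_L\sqrt n$, and multiplying lengths by $c_*n^{-\beta}$, where $c_*=c_0^{-1/\nu}$.

A rescaled sample from $\pi_\infty$, restricted to the positions where it is finite, converges to a profile in the Skorokhod sense. On the positive side this is \eqref{eq:asym}. On the negative side, \eqref{eq:cov} gives $\E\ell=\sigma_L^2/(2p)$ and
\[\frac{\sigma_L}{\E\ell}(1-\E e^{i\lambda Y})\sim\sigma_LB+2\cos\omega\,\sigma_RA\sim c_0\lambda^\nu(e^{i\zeta}+2\cos\omega\,e^{-i\zeta})=c_0\lambda^\nu e^{i(\omega-\zeta)}.\]
Reversal exchanges $(X,\sigma_R)$ with $(\wt X,\sigma_L)$ and preserves $c_0$. So $g\mapsto g*G_{0,1}$ has an invariant law which converges to a dual profile under the same rescaling.

\subsection{The diameter}

Let $\sD[s,t]$ be the largest finite value of $d(s',t')$ with $s\le s'\le t'\le t$. It bounds all finite values of $G_{s,t}$.

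\begin{proposition}\label{prop:diam}
For every $q\geq 1$ we have $\E\,\sD[0,n]^q\le C_qn^{q\beta}$.
\end{proposition}
\begin{proof}
We use an inequality of Hoffmann-J\o rgensen type. Suppose that $W[s,t]$ is a shift-invariant function of the steps in $[s,t]$ which is monotone and subadditive in the interval, with $W[t,t+1]\le2$. Stopping each time that $W$ exceeds $x\geq1$ gives
\begin{equation}\label{eq:hj}
\p[W[0,n]>k(x+2)]\le\p[W[0,n]>x]^k .
\end{equation}
This applies to $\sD$, so it suffices to show that $\sD[0,n]=O_\p(n^\beta)$. Let
\[Q(s,t)=\max_{x\ge0}\min_{y\ge0}G_{s,t}(x,y),\qquad Q^*[s,t]=\max_{s\le s'\le t'\le t}Q(s',t').\]
Then $Q$ is subadditive, and \eqref{eq:hj} applies to $Q^*$.

\emph{Step 1: for each $\delta\in(0,1)$,}
\begin{equation}\label{eq:step1}
\max_{x\ge\delta\sqrt n}\ \min_{y\ge0}G_{0,n}(x,y)=O_\p(n^\beta).
\end{equation}
Let $f_n\sim\pi_0$ be independent of the walk, and let $f_s=G_{s,n}*f_n$. The lowest finite position of $f_s$ is $\min_{[s,n]}\sL-\sL_s$. So, as $s$ decreases, $f_s$ returns infinitely often to the set of functions with no block. The invariant measure $\sum_m\pi_m$ restricts to $\pi_0$ on this set. Hence $f_\sigma\sim\pi_0$ at the time $\sigma$ of the $N$th return.

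Take $N=\lceil M\sqrt n\rceil$. Let $E_1$ be the event that on $[0,n]$ the walk has oscillation less than $N$ and there are fewer than $N$ returns. Its probability is close to $1$ for large $M$. Let $E_2$ be the event that $\sL_{-n}\le\sL_0-3N$ and $|\sR-\sR_0|<\delta\sqrt n-1$ on $[-n,0]$. It is independent of $(E_1,f_0)$, and for large $n$ its probability is at least $c(\delta,M)>0$.

On $E_1\cap E_2$ we have $\sigma\in[-n,0]$ and $f_0(x)=f_\sigma(x+\sR_\sigma-\sR_0)$ for $x\ge\delta\sqrt n$. By independence, the oscillation of $f_0$ on $[\delta\sqrt n,N]$ is therefore $O_\p(n^\beta)$ on $E_1$. On $E_1$ we also have $f_0(N)=f_n(N+\sR_n-\sR_0)$. For $x\in[\delta\sqrt n,N]$ there is $y\in[0,2N]$ with
\[G_{0,n}(x,y)=[f_0(x)-f_0(N)]+[f_n(N+\sR_n-\sR_0)-f_n(y)].\]
Positions $x>N$ contribute nothing on $E_1$. This proves \eqref{eq:step1}.

\emph{Step 2: $\E Q^*[0,n]=O(n^\beta)$.} Let $\tau$ be the first time that $\sR$ has dropped by $\lceil\delta\sqrt n\rceil$. On $\{\tau\le n\}$, the left side of \eqref{eq:step1} equals $Q(\tau,n)$. For small $\delta$ we have $\p[\tau\le n/2]\ge\frac12$. By the strong Markov property, for each $\eps>0$ there is $C$ such that for every large $n$ some $m\in[n/2,n]$ satisfies $\p[Q(0,m)>Cn^\beta]\le\eps$.

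Fix $k\ge2$ and apply this with $\lfloor n/k\rfloor$ in place of $n$ and $\eps=1/(100k)$. Cover $[0,n]$ by at most $5k$ consecutive intervals $I$ of length $m$. Then $Q^*[0,n]\le2\max_IQ^*[I]+\sum_IQ(I)$. Let $w_n=2+\E Q^*[0,n]$. We use \eqref{eq:hj} to bound the maximum, and again to pass from the median to the mean. This gives
\[w_n\le C(\log k)\,w_{\lfloor n/k\rfloor}+C_kn^\beta\]
with $C$ absolute. Choosing $k$ so that $Ck^{-\beta}\log k\le\frac12$ yields $w_n=O(n^\beta)$.

\emph{Step 3: general pairs.} Suppose that $e_t$ lies on the positive half of the boundary at time $s$. A marker started from $1$ at time $s$ cannot overtake the tail of $e_t$, which reaches $0$ at time $t$. So if the marker ends at a position $y\ge0$, it has visited that tail. Thus $d(s,t)\le Q(s,t)+2$.

By reversal, $d(s,t)=O_\p(n^\beta)$ uniformly over $0\le s\le t\le n$ such that $e_s$ is on the boundary at time $t$. By Lemma~\ref{lem:reflect} and Lemma~\ref{lem:merge}(i), the same bound holds uniformly when $e_t$ is on the rightmost path from the head of $e_s$.

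Finally, suppose that $s<t$ and $d(s,t)<\infty$. Then $\ol\phi_{s,t}(1)\le0$. So we can go from $e_s$ to $e_t$ by following the rightmost path to position $\ol\phi_{s,t}(1)$, and then following the boundary at time $t$. Both pieces have just been bounded.
\end{proof}

\subsection{Passage to the limit}\label{ss:limit}

Let $K^n_{s,t}$ be the rescaled version of $G_{\lfloor ns\rfloor,\lfloor nt\rfloor}$, extended by $\infty$ off the lattice. We use \emph{epi-convergence}: $F_n\to F$ if $\liminf F_n(z_n)\ge F(z)$ whenever $z_n\to z$, and for each $z$ there are $z_n\to z$ with $F_n(z_n)\to F(z)$. The lower semicontinuous functions $\R^2\to[0,\infty]$ form a compact metrizable space in this topology. So $(Z^n,(K^n_{s,t})_{s,t\in\T})$ has subsequential limits in law. We use Skorokhod representations without further comment.

\begin{lemma}\label{lem:flow}
For fixed $s,x$, the rescaled markers $\ol\phi,\ol\psi$ converge to $\phi_{s,\cdot}(x),\psi_{s,\cdot}(x)$, jointly with $Z^n\to Z$.
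\end{lemma}
\begin{proof}
For $\ol\psi$ this is Donsker's theorem. For $\ol\phi$, sum over the removals, with $i,j,k$ as in \eqref{eq:cycle}. This gives
\[\ol\phi^{\,+}_t=\ol\phi^{\,+}_0+\int_0^t\one_{\{\ol\phi>0\}}d\sR+\sum(j+1),\qquad \ol\phi^{\,-}_t=\ol\phi^{\,-}_0+\int_0^t\one_{\{\ol\phi\le0\}}d\sL+\sum(i-k).\]
The second identity shows that there are $O_\p(\sqrt n)$ removals in time $O(n)$. By \eqref{eq:cycle}, the means of $j+1$ and $i-k$ are $\sigma_L\sigma_R\cos\omega/p$ and $\sigma_L^2/(2p)$. So in
\[U^n=n^{-1/2}\big(\ol\phi^{\,+}/\sigma_R-2\cos\omega\,\ol\phi^{\,-}/\sigma_L\big)\]
the removal terms are centered, and they vanish by the law of large numbers.

What remains is a martingale whose conditional variances are bounded above and below. It is tight, and its limits are continuous and spend no time at $0$. The stochastic integrals therefore converge, and every limit solves \eqref{eq:sde}. Pathwise uniqueness identifies the limit.
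\end{proof}

Let $O_{s,t}$ be the oscillation of $Z$ on $[s,t]$, and let $\CC_{s,t}(x)=\{y:(x,y)\in\CC_{s,t}\}$. Monotonicity and Lemmas~\ref{lem:merge} and~\ref{lem:flow} give the following.
\begin{enumerate}[({C}1)]
\item Each section $\CC_{s,t}(x)$ is a non-empty compact interval. If $x\notin S_{s,t}$, it is the single point $x+R_t-R_s$ or $x-(L_t-L_s)$. If $x\in S_{s,t}$, it is contained in $[\min_{[s,t]}L-L_t,\ R_t-\min_{[s,t]}R]\subseteq[-O_{s,t},O_{s,t}]$.
\item With probability tending to $1$ as $\varrho\to0$, all $x\in[-\varrho,\varrho]$ have the same section.
\end{enumerate}

\begin{lemma}\label{lem:glue}
Suppose that $K^n_{s,t}\to K$, and that $f^n$ are rescaled samples from $\pi_\infty$ which are independent of $K^n_{s,t}$ and converge to a profile $f$. Then almost surely $K^n_{s,t}*f^n\to K*f$.
\end{lemma}
\begin{proof}
The lower bound follows by compactness, since the sections are locally bounded.

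For the upper bound, suppose that $(x_n,y_n)\to(x,y)$ and $K^n_{s,t}(x_n,y_n)\to K(x,y)<\infty$. The relevant blocks have length $O(\log n)$. By Lemma~\ref{lem:planar}(ii) we may therefore assume that $f^n(y_n)<\infty$. Then $\limsup f^n(y_n)\le\max(f(y^-),f(y^+))$. This suffices if $f$ is continuous at $y$.

To treat the jumps, recall that any function of one real variable is at least its lower limit from the left, and at least its lower limit from the right, outside a countable set. Apply this to $y\mapsto\min_{x\in I}K(x,y)$ for each compact rational interval $I$. By independence, $f$ has no jump in any of the exceptional sets. So if $f$ jumps at $y$, we can find $(x',y')$ arbitrarily close to $(x,y)$ with $K(x',y')\le K(x,y)+\eps$ and with $y'$ on the side of $y$ where $f$ is lower. We then apply the previous paragraph at $(x',y')$.
\end{proof}

\begin{proposition}\label{prop:adm}
Every subsequential limit $(Z,K)$ is admissible. Along the same subsequence, $c_*n^{-\beta}d(\lfloor ns\rfloor,\lfloor nt\rfloor)$ converges jointly to $K_{s,t}(0,0)$.
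\end{proposition}
\begin{proof}
Property (A1) is inherited from the walk. Rounding of times is harmless: by Lemma~\ref{lem:planar}(ii), one more step moves the epigraph of $G$ by at most a constant times one plus the size of the step.

We turn to (A3). By Lemma~\ref{lem:flow} and monotonicity, limits of pairs at finite distance lie in $\CC_{s,t}$. Conversely, let $(x,y)\in\CC_{s,t}$. The faces have size $O(\log n)$, so there are live points $x_n^\pm\to x\pm\eps$. By reversal there are also pairs $(z_n,y_n)$ at finite distance with $y_n\to y$.

If $z_n\in[x_n^-,x_n^+]$, then this pair is within $\eps+o(1)$ of $(x,y)$. If $z_n<x_n^-$, then $y_n\le\ol\psi(x_n^-)$. By Lemma~\ref{lem:planar}(i), the pair $(x_n^-,\max\{y_n,\ol\phi(x_n^-)\})$ is then at finite distance, and its second coordinate tends to $y$. The case $z_n>x_n^+$ is symmetric. So $(x,y)$ is a limit of pairs at finite distance. Proposition~\ref{prop:diam} now gives (A3); off $S_{s,t}$ the paths are trivial.

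Proposition~\ref{prop:burke}, Lemma~\ref{lem:glue}, and reversal give (A4).

For (A2), we apply Lemma~\ref{lem:glue} on each of $[t,u]$, $[s,t]$, and $[s,u]$. This shows that $K_{s,u}*f=K_{s,t}*K_{t,u}*f$ for almost every profile $f$. By full support the identity holds for every continuous $f$. Taking $f=N|\cdot-y|$ and letting $N\to\infty$ gives (A2), by lower semicontinuity.

Finally, fix $h>0$. By Lemmas~\ref{lem:planar}(i) and~\ref{lem:merge}(ii), with high probability for small $\varrho$, all live points in $[-\varrho,\varrho]$ at time $s$ reach the same points at time $s+h$. Changing the starting point among them then changes $K^n_{s,t}$ by at most the rescaled diameter of $[s,s+h]$, which is $O_\p(h^\beta)$. By reversal the same holds for the endpoint. Since $d=2+G(1,0)$, the last claim follows.
\end{proof}

\section{Uniqueness}\label{s:unique}

Let $K,K'$ be admissible, and couple them to be conditionally independent given $Z$. By (A1), the conditional law of either family given $Z$ factorizes over any partition of time, and each factor depends only on the increments of $Z$ in its own interval. So (A1) holds jointly for $(Z,K,K')$. We will show that $K=K'$.

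The \emph{rescaling by} $r$ of $K$ is $r^{-\beta}K_{rs,rt}(\sqrt r\,x,\sqrt r\,y)$. Together with the rescaled $Z$, it is admissible with the same constants $C_q$. The estimates below depend on $K,K'$ only through these constants, so they are uniform in $r$. Throughout, $f$ and $g$ are a profile and a dual profile which vanish at $0$ and are independent of each other and of everything else. Primed quantities refer to $K'$.

\subsection{Bottlenecks}

\begin{lemma}\label{lem:mean}
We have $\E(K_{0,1}*f)(0)=0$. Moreover, there is $\delta>0$ such that
\[\p\big[\min_yK_{0,1/2}(0,y)\ge2\delta\big]\ge2\delta .\]
\end{lemma}
\begin{proof}
Let $f_0=K_{0,1}*f$ and $x>0$. If $x\notin S_{0,1}$, then $f_0(x)=f(x+R_1)$, which has conditional mean zero. Otherwise $|f_0(x)|\le\Delta_{0,1}+\sup_{|y|\le O_{0,1}}|f(y)|$, which is integrable. So $\E f_0(x)\to0$ as $x\to\infty$. By (A4) we have $\E f_0(x)=\E f_0(0)$, and the first claim follows.

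Let $m=\min_yK_{0,1}(0,y)$ be attained at $y_1$, and let $y_2$ be the endpoint of $\CC_{0,1}(0)$ farthest from $y_1$. Then
\[f_0(0)\le m+f(y_1)-\big(f(y_1)-f(y_2)-\Delta_{0,1}\big)^+ .\]
Hence $\E m\ge\E(f(y_1)-f(y_2)-\Delta_{0,1})^+$. The right side is bounded below by a positive constant. Indeed, $\CC_{0,1}(0)$ has positive length with positive probability, $\Delta_{0,1}$ is tight, and the increments of $f$ are unbounded in both directions. Since $m\le\Delta_{0,1}$ is bounded in $L^2$, the second claim follows after rescaling.
\end{proof}

\begin{lemma}\label{lem:neck}
For every $\eps>0$ there are $\varrho,p_0>0$ such that the following holds with probability at least $2p_0$. On $\CC_{0,1}\cap\{|x|\le\varrho\}$, each of $K_{0,1}$ and $K'_{0,1}$ has oscillation at most $\eps$, and $K_{0,1}\ge\delta$.
\end{lemma}
\begin{proof}
Call an interval \emph{mixing} if its $\Delta$ and $\Delta'$ are at most $\min(\eps/2,\delta)$ and all $|x|\le\varrho$ have the same section. By (A3) and (C2), we can choose $h<\frac12$ and then $\varrho$ so that an interval of length $h$ is mixing with probability at least $1-\delta/2$. For large $M$, the following events then have probabilities bounded below, and they are independent.
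\begin{enumerate}
\item $[0,h]$ is mixing, $\min_yK_{0,1/2}(0,y)\ge2\delta$, and $\varrho+O_{0,1/2}\le M$.
\item On $[\frac12,1-h]$, each of $L,R$ drops by more than $M$ and ends within $\varrho$ of its minimum.
\item $[1-h,1]$ is mixing.
\end{enumerate}
Suppose that all three occur. By (C1), every causal path from $[-\varrho,\varrho]$ is in $[-\varrho,\varrho]$ at time $1-h$. Its portion on $[h,1-h]$ can therefore be completed to any pair of endpoints in $\CC_{0,1}\cap\{|x|\le\varrho\}$, at a cost of at most $\eps$ in either metric. This bounds the oscillations. Similarly $K_{0,1}\ge2\delta-\Delta_{0,h}\geq\delta$ on this set.
\end{proof}

\subsection{Geodesics between profiles}

Let $H=g+K_{0,1}*f$ and $O=O_{0,1}$. For $B\geq1$, let
\[\mathcal H_B=\big\{\min_{[-O,O]}H\le\min_{[-B,B]}H\big\}.\]
For $M\geq 1$, let $\CG_M$ be generated by the data in $[0,1]$, by $g$ on $[-M,M]$, and by $f$ on $[-M-L_1,M+R_1]$.

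\begin{lemma}\label{lem:palm}
There are $q,C<\infty$ such that the following hold.
\begin{enumerate}[(i)]
\item If $Y\ge0$ is $\CG_M$-measurable, then $\E[Y;\mathcal H_B,\,O<M]\le CM^CB^{-2(1-\beta)}\|Y\|_q$.
\item If $Y\ge0$ depends only on the data in $[0,1]$, then $\E[Y;\mathcal H_B]\le CB^{-2(1-\beta)}\|Y\|_{2q}$.
\item Fix $\eps,\varrho\in(0,1)$. Let $E$ be an event of probability at least $\eps$ which is determined by the data in $[0,1]$ and by $K_{0,1}*f$ and $K'_{0,1}*f$ on $[-1,1]$. Then
\[\p\big[E,\ H(x)>H(0)\text{ for }\varrho\le|x|\le B\big]\ge c(\eps,\varrho)B^{-2(1-\beta)}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
On $\{O<M\}$, property (C1) shows that $H|_{[-M,M]}$ is $\CG_M$-measurable. It also shows that, given $\CG_M$, the increments of $H$ beyond $M$ and beyond $-M$ are independent stable processes as in Lemma~\ref{lem:stable}.

Part (i) is trivial if $B<2M$. Otherwise let $m=\min_{[-M,M]}H$. By \eqref{eq:persist}, on $\{O<M\}$ we have
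\[\p[\mathcal H_B\,|\,\CG_M]\le CB^{-2(1-\beta)}\big[(H(M)-m)(H(-M)-m)\big]^{\nu(1-\beta)} .\]
By (A4), the unconditional law of $H-H(0)$ is the one in Lemma~\ref{lem:stable}. So (i) follows from that lemma, scaling, and H\"older's inequality.

For (ii), apply (i) to $Y\one_{\{M-1\le O<M\}}$ and sum over $M$, using the Gaussian tail of $O$.

For (iii), choose $M$ and $\Lambda$ so that with probability at least $\eps/2$ the event $E$ occurs, $O<M$, and $K_{0,1}*f$ has oscillation at most $\Lambda$ on $[-M,M]$. Independently, $g\ge\Lambda+2$ on $\{\varrho\le|x|\le M\}$ with positive probability. Now apply the lower bound in \eqref{eq:persist}, with $y=1$, on each side.
\end{proof}

Fix $A\ge2$. Let $\CB=\{O_{0,1}\le A/4\}$, so that $\p[\CB^c]\le Ce^{-cA^2}$. Let $W_t=[-A-L_t,A+R_t]$. On $\CB$ we have $[-A/2,A/2]\subseteq W_t\subseteq[-2A,2A]$, and no causal path enters or leaves $W_t$.

Choose $(x_0,x_1)$ measurably to minimize $g(x_0)+K_{0,1}(x_0,x_1)+f(x_1)$ subject to $x_0\in W_0$. Using (A2) and repeated bisection, extend it to a $K$-geodesic $(x_t)$. On $\CB$, the point $x_s$ minimizes $g*K_{0,s}+K_{s,1}*f$ over $W_s$.

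Consider a dyadic interval $[s,s+r]$. The functions $g*K_{0,s}$ and $K_{s+r,1}*f$ are a dual profile and a profile, independent of each other and of the data in the interval. So Lemma~\ref{lem:palm} applies after rescaling by $r$. If $\CB$ occurs and the interval is active, then $\mathcal H_B$ occurs with $B=A/(2\sqrt r)$. Part (ii) and (A3) give
\begin{equation}\label{eq:count}
\E\big[\#\{\text{active intervals of length }r\};\CB\big]\le Cr^{-\beta},\qquad \E\Big[\sum_{\text{active}}\Delta'_{s,s+r};\CB\Big]\le CA^{-2(1-\beta)} .
\end{equation}

Let $F_r$ and $F'_r$ be the values of $(K_{0,1}*f)(0)$ and $(K'_{0,1}*f)(0)$ computed from the families rescaled by $r$.

\begin{proposition}\label{prop:tip}
We have $\E|F_r-F'_r|\to0$ as $r\to0$ along powers of $2$.
\end{proposition}
\begin{proof}
Fix $\eps>0$. We will show that for all small $r$,
\begin{equation}\label{eq:oneside}
\p[F'_r>F_r+\eps]\le5\eps\qquad\text{or}\qquad\p[F_r>F'_r+\eps]\le5\eps .
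\end{equation}
This suffices, because $F_r-F'_r$ has mean zero by Lemma~\ref{lem:mean} and is bounded in absolute value by $\Delta_{0,1}+\Delta'_{0,1}$.

\emph{Step 1: one of the two metrics often wins.} In this step the families are rescaled by $r$, and no choice depends on $r$. Choose $\lambda>1$ with
\begin{equation}\label{eq:lam}
\p\big[(\lambda-1)\max(\Delta_{0,1},\Delta'_{0,1})>\eps/2\big]\le\eps .
\end{equation}
Let $\delta'=(\lambda-1)\delta/2$, and take $\varrho,p_0$ from Lemma~\ref{lem:neck} with $\delta'$ in place of $\eps$. Say that $K'$ \emph{wins} on $[s,t]$ if
\[K'_{s,t}\le\lambda K_{s,t}-\delta'(t-s)^\beta\qquad\text{on }\CC_{s,t}\cap\{|x|\le\varrho\sqrt{t-s}\},\]
and make the symmetric definition for $K$. On the event of Lemma~\ref{lem:neck}, the kernel with the smaller minimum wins. So on every interval one of $K,K'$ wins with probability at least $p_0$.

Choose $J$ with $(1-p_0)^J\le\eps$. Choose dyadic times $0=u_0<u_1<\dots<u_{2J}=1$ whose ratios are so large that, with probability at least $1-\eps$,
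\begin{equation}\label{eq:osc}
O_{0,u_k}\le\tfrac12\varrho\sqrt{u_{k+1}-u_k}\qquad\text{for all }k<2J .
\end{equation}
By (A4), we can choose $\varrho_0\in(0,1)$ with $\varrho_0\le\frac12\varrho\min_k\sqrt{u_{k+1}-u_k}$ such that, with probability at least $1-\eps$,
\begin{equation}\label{eq:flat}
K_{0,1}*f\text{ and }K'_{0,1}*f\text{ have oscillation at most $\eps/4$ on }[-\varrho_0,\varrho_0].
\end{equation}

For each $r$, one of $K,K'$ wins with probability at least $p_0$ on each of $J$ of the intervals $[u_k,u_{k+1}]$. Call $r$ \emph{bad} if this is true of $K'$ and $\p[F'_r>F_r+\eps]>5\eps$. By symmetry, \eqref{eq:oneside} will follow once we show that only finitely many $r$ are bad.

\emph{Step 2: a bad scale produces a defect.} Along a $K$-geodesic $(x_t)$, the function
\[w(s,t)=K'_{s,t}(x_s,x_t)-\lambda K_{s,t}(x_s,x_t)\]
is subadditive. Hence so is its positive part $w^+$.

Let $r$ be bad, and rescale by $r$. Let $E$ be the event that $F'_r>F_r+\eps$, that $(\lambda-1)\Delta_{0,1}\le\eps/2$, that \eqref{eq:osc} and \eqref{eq:flat} hold, and that $K'$ wins on some $[u_k,u_{k+1}]$. By \eqref{eq:lam} and the independence in (A1), we have $\p[E]\ge\eps$.

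Suppose that $E$ occurs. Let $(x_t)$ be a $K$-geodesic such that $|x_0|\le\varrho_0$ and $x_1$ attains the minimum in $(K_{0,1}*f)(x_0)$. Then
\[K'_{0,1}(x_0,x_1)-K_{0,1}(x_0,x_1)\ge(K'_{0,1}*f)(x_0)-(K_{0,1}*f)(x_0)\ge\eps/2 ,\]
so $w(0,1)\ge0$. On the other hand, \eqref{eq:osc} and (C1) give $|x_{u_k}|\le\varrho\sqrt{u_{k+1}-u_k}$. So on the interval where $K'$ wins,
\[w(u_k,u_{k+1})\le-\delta'',\qquad\text{where }\delta''=\delta'\min_l(u_{l+1}-u_l)^\beta .\]
By subadditivity,
\begin{equation}\label{eq:defect}
w^+(0,u_k)+w^+(u_{k+1},1)\ge w^+(0,1)+\delta'' .
\end{equation}

\emph{Step 3: the total defect is bounded.} We return to the original scale and to the geodesic constructed before \eqref{eq:count}. Let
\[V_r=\one_\CB\sum_{k=0}^{1/r-1}w^+(kr,(k+1)r).\]
This increases as $r$ decreases. Since $w^+$ vanishes on inactive intervals and is at most $\Delta'$ on active ones, \eqref{eq:count} gives
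\begin{equation}\label{eq:budget}
\E V_r\le CA^{-2(1-\beta)}\qquad\text{for all $r$ and $A$.}
\end{equation}

Let $h$ be a power of $2$ such that every $u_k$ lies in $h\Z$. Let $r$ be bad. On each of the $1/r$ dyadic intervals of length $r$, apply Lemma~\ref{lem:palm}(iii) with the event $E$, the radius $\varrho_0$, and $B=2A/\sqrt r$. If the event of that lemma and $\CB$ both occur, then the geodesic enters the interval within $\varrho_0\sqrt r$ of $0$. So \eqref{eq:defect} applies to it. Therefore
\[\E[V_{hr}-V_r]\ge\delta''r^{\beta-1}\Big(c\,(r/A^2)^{1-\beta}-\p[\CB^c]\Big),\]
where $c>0$ depends on neither $r$ nor $A$.

Suppose that there are bad scales $r_1,\dots,r_N$ with $r_{i+1}\le hr_i$. We add these inequalities, multiply by $A^{2(1-\beta)}$, and let $A\to\infty$. By \eqref{eq:budget} we get $Nc\delta''\le C$. So only finitely many scales are bad.
\end{proof}

\subsection{Exchanging the two metrics}

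Let $H'=g+K'_{0,1}*f$, and let $Y_M=|\min_{[-M,M]}H-\min_{[-M,M]}H'|$.

\begin{lemma}\label{lem:local}
Fix $M$ and compute $Y_M$ from the families rescaled by $r$. Then $Y_M\to0$ in every $L^q$ as $r\to0$ along powers of $2$.
\end{lemma}
\begin{proof}
Since $Y_M\le\Delta_{0,1}+\Delta'_{0,1}$, it suffices to prove convergence in probability. Let $f_t=K_{t,1}*f$ and $f'_t=K'_{t,1}*f$. For each dyadic $t<1$, Proposition~\ref{prop:tip}, applied to the families rescaled by $1-t$, gives $f_t(0)-f'_t(0)\to0$ in probability.

Fix $x$ and a small power of two $h$. If $x\notin S_{0,1}$, then $f_0(x)=f'_0(x)$. Otherwise let $t$ be the first positive multiple of $h$ with $x\in S_{0,t}$. By (A2), (A3), and (C1),
\[|f_0(x)-f_t(0)|\le\Delta_{t-h,t}+\sup\{|f_t(y)-f_t(0)|:|y|\le O_{t-h,t}\}.\]
The maxima of $\Delta$ and $O$ over the $1/h$ intervals tend to $0$ in probability as $h\to0$, uniformly in $r$. Given the data up to time $t$, the function $f_t$ is a profile. So the right side tends to $0$ in probability, uniformly in $r$. The same holds for $f'$. Hence $H(x)-H'(x)\to0$ in probability as $r\to0$.

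Finally, $H-H(0)$ and $H'-H'(0)$ have a fixed law. Under it, the minimum over $[-M,M]$ is the limit of the minima over finer and finer grids.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:unique}]
We first show that $K=K'$. By translation and rescaling, it is enough to treat the interval $[0,1]$. For dyadic $s\in[0,1]$ let
\[\Gamma_s=\min_{W_s}\big(g*K'_{0,s}+K_{s,1}*f\big),\]
where $K'_{0,0}$ and $K_{1,1}$ act as the identity.

Consider a dyadic interval $[s,s+r]$, rescaled by $r$, with dual profile $g*K'_{0,s}$ and profile $K_{s+r,1}*f$. On $\CB$, the quantity $r^{-\beta}(\Gamma_{s+r}-\Gamma_s)$ is the difference of the minima of $H'$ and $H$ over the rescaled window $W_s$. These two functions agree outside $[-O,O]$. So the difference vanishes unless $\mathcal H_B$ or its analog for $H'$ occurs, where $B=A/(2\sqrt r)$. Its absolute value is always at most $\Delta_{0,1}+\Delta'_{0,1}$, and it is at most $Y_M$ when $O<M\le B$.

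We sum over the $1/r$ intervals and use Lemma~\ref{lem:palm}(i) and (ii). The powers of $r$ cancel, and we get
\[\E\big[|\Gamma_1-\Gamma_0|;\CB\big]\le CM^C\|Y_M\|_q+C\big\|(\Delta_{0,1}+\Delta'_{0,1})\one_{\{O\ge M\}}\big\|_{2q}.\]
Letting $r\to0$ and then $M\to\infty$ shows that $\Gamma_0=\Gamma_1$ almost surely on $\CB$. That is,
\[\min_{|x|\le A,\ y}\big[g(x)+K_{0,1}(x,y)+f(y)\big]=\min_{|x|\le A,\ y}\big[g(x)+K'_{0,1}(x,y)+f(y)\big].\]
By full support, this holds on $\CB$ for all continuous $f$ and $g$ simultaneously. Take $g=N|\cdot-x|$ and $f=N|\cdot-y|$, let $N\to\infty$, and then let $A\to\infty$. Lower semicontinuity gives $K_{0,1}=K'_{0,1}$.

Thus the admissible law is unique. Two conditionally independent copies agree, so $K$ is determined by $Z$. By (A1), $K_{s,t}$ is determined by the increments of $Z$ on $[s,t]$. Proposition~\ref{prop:adm} now gives existence and convergence along the full sequence, with $D(s,t)=K_{s,t}(0,0)$.

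Part (i) of Theorem~\ref{thm:main} follows from (A2), and part (ii) from (A3) and (C2). Part (iii) holds because translates and rescalings of $K$ are admissible.

It remains to show that $D>0$. The function $m(t)=\min_yK_{0,t}(0,y)$ is non-decreasing. By Lemma~\ref{lem:mean} and scaling, $\p[m(t)>0]$ is a positive constant. So the event that $m(t)>0$ for all $t>0$ has positive probability. By Blumenthal's zero-one law it has probability one.
\end{proof}

\section{Dimension of causal paths}\label{s:dim}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
By (A3) and the Borel--Cantelli lemma, almost surely for every $\beta'<\beta$ there is $C$ such that $\Delta_I\le C|I|^{\beta'}$ for all dyadic intervals $I\subseteq[0,1]$.

Suppose that a causal path from $x$ to $y$ has quantum dimension less than $\beta'<\beta$. The unions of the active intervals of successive generations form a decreasing sequence of compact sets. We can cover a neighborhood of their intersection by finitely many non-overlapping dyadic intervals $I$ with $\sum|I|^{\beta'}<\eps$. By compactness, the rest of $[0,1]$ is a finite union of inactive dyadic intervals. So $K_{0,1}(x,y)\le C\eps$ by (A2) and (A3). As $\eps$ is arbitrary, $K_{0,1}(x,y)=0$. This proves the lower bound.

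By \eqref{eq:count}, the geodesic between $g$ and $f$ almost surely has quantum dimension at most $\beta$ on $\CB$. Condition on $(Z,K)$ and take $A$ large. By full support, with positive probability the endpoints of this geodesic lie in any given neighborhood of $(x,y)$. If the neighborhood is small, then $K_{0,1}>0$ on it by lower semicontinuity. The dimension is then exactly $\beta$.
\end{proof}

\begin{remark}
Our results concern the critical angle only. At the endpoint $\kappa=2$, the exponent $\beta$ equals the value $1/3$ found in \cite{BGW}.

For $\theta<\theta_c$ the light cones are $\SLE_\kappa(\rho)$ ranges. When $\rho=\kappa-4$, they arise from bipolar-oriented maps with $p_{ij}\approx(i+j)^{-\alpha-2}$ and $\alpha=4/\kappa-1$ \cite{KM}. For these weights, the quadratic equation in Step 3 of Lemma~\ref{lem:wh} is formally replaced by $(B^{\alpha+1}-A^{\alpha+1})/(B-A)=0$, which leads to the stable index $-\rho/2$. This expression also equals $\nu$ at $\rho=-2-\frac\kappa2$. We conjecture that throughout the light cone regime, shortest directed distances scale as quantum length to the power $-2/\rho$.
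\end{remark}

\end{document}
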